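\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setenumerate[1]{label={\arabic*)}}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{que}{Question}
\theoremstyle{definition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{pro}[theo]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand\D{\mathcal D}
\newcommand\R{\mathbb R}
\newcommand\av[1]{\langle #1\rangle}
\newcommand\lh[1]{{#1}^{\mathrm l}}
\newcommand\rh[1]{{#1}^{\mathrm r}}
\newcommand\eps\varepsilon

\begin{document}

\title{Good-$\lambda$ Inequalities for Multiparameter Haar Series}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The maximal function and the square function of a $d$-parameter Haar series satisfy good-$\lambda$ inequalities in both directions, for every $d$ and every product $A_\infty$ weight, with the optimal order of decay. The two levels have to be separated by a definite factor, $2^d-1$ in one direction and $\sqrt d$ in the other. Counterexamples show that neither factor can be lowered.
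\end{abstract}

\section{Introduction}

We extend the good-$\lambda$ inequalities of Burkholder and Gundy to Haar series in any number of parameters. The starting point is Weigt's method \cite{Wei} for estimating Haar functions that are restricted to an arbitrary set.

Let $\D$ be the set of dyadic intervals of $\R$. For $I\in\D$ with halves $\lh I,\rh I$ put $h_I=1_{\rh I}-1_{\lh I}$. A \textbf{rectangle} is a set $R=I_1\times\dots\times I_d$ with all $I_k\in\D$. We write $h_R=h_{I_1}\otimes\dots\otimes h_{I_d}$, and $\av f_R$ for the mean of $f$ on $R$. The \textbf{maximal function} and the \textbf{square function} of a real function $f=\sum_Ra_Rh_R\in L^2(\R^d)$ are
\[f^*(x)=\sup_{R\ni x}|\av f_R|,\qquad Sf=\Bigl(\sum_Ra_R^21_R\Bigr)^{1/2}.\]
A \textbf{Haar multiplier} is an operator $Tf=\sum_R\tau_Ra_Rh_R$ with $\tau_R\in[-1,1]$. A positive weight $w$ belongs to $A_\infty$ if there are $K\geq1$ and $0<\sigma\leq1$ such that on all rectangles
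\[\av{w^{1+\sigma}}_R\leq K\av w_R^{1+\sigma},\qquad\av{w^{-\sigma}}_R\leq K\av w_R^{-\sigma}.\]
These are the weights that satisfy Muckenhoupt's $A_r$ condition on rectangles for some $r<\infty$. Our main result reads as follows.

\begin{theo}\label{theo_main}
Let $w\in A_\infty$. There is $c=c(d,K,\sigma)>0$ such that for all $f\in L^2(\R^d)$, all Haar multipliers $T$ and all $\lambda,\eps>0$ we have
\begin{align}
w\{f^*>\beta\lambda,\ Sf\leq\eps\lambda\}&\leq2e^{-c((\beta-2^d+1)/\eps)^{2/d}}\,w\{f^*>\lambda\},\label{eq_one}\\
w\{(Tf)^*>\beta\lambda,\ f^*\leq\eps\lambda\}&\leq2e^{-c((\beta-2^d+1)/\eps)^{1/d}}\,w\{(Tf)^*>\lambda\}\label{eq_two}
\end{align}
if $\beta>2^d-1$, and
\begin{equation}\label{eq_three}
w\{Sf>\beta\lambda,\ f^*\leq\eps\lambda\}\leq2e^{-c((\beta^2-d)/\eps^2)^{1/d}}\,w\{Sf>\lambda\}
\end{equation}
if $\beta>\sqrt d$. For $\beta<2^d-1$ in \eqref{eq_one} and \eqref{eq_two}, and for $\beta\leq\sqrt d$ in \eqref{eq_three}, these inequalities fail with every factor that tends to $0$ as $\eps\to0$, even for $w=1$.
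\end{theo}

\begin{rem}
The idea taken from \cite{Wei} is to attach to each interval an energy $b^2g(q)$, where $b$ is the current partial sum and $q$ is the density of the set. Passing to the next generation then amounts to an inequality for a quadratic form. We use this with $g(q)=q^p$ for $p$ slightly above or below $1$. The error that arises can be bounded by an energy of the same kind in the remaining variables, and this permits an induction on $d$. The second ingredient is a geometric replacement for stopping times, Lemma \ref{lem_box}.
\end{rem}

For $d=1$, inequalities of the form \eqref{eq_one} and \eqref{eq_three} go back to Burkholder and Gundy \cite{BG,Bur}. The Gaussian decay in \eqref{eq_one} is due to Chang, Wilson and Wolff \cite{CWW}, and \eqref{eq_two} is the dyadic model of the inequality of Coifman and Fefferman \cite{CF}. The martingale proofs stop at the first time that the level $\lambda$ is crossed.

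For $d\geq2$ there is no such first time, and the theory has relied on two substitutes. One consists of estimates of Fefferman--Stein type such as
\[|\{Sf>\lambda\}|\leq C|\{f^*>\lambda\}|+\frac C{\lambda^2}\int_{\{f^*\leq\lambda\}}(f^*)^2;\]
see \cite{GS,Bro,Mer} and the recent papers \cite{Rey,Che}. They contain no small factor, and they do not show that $f^*$ and $Sf$ are large at the same points. The other is Pipher's iteration of Hilbert space valued one-parameter estimates \cite{Pip}, which gives exponential integrability of $f$ when $Sf$ is bounded; see also \cite{LPW}. It does not give a bound relative to the set $\{f^*>\lambda\}$. To our knowledge it has remained open whether the good-$\lambda$ inequalities themselves hold for any $d\geq2$, even for $w=1$ and with no rate. Theorem \ref{theo_main} answers this. Only the endpoint $\beta=2^d-1$ is left undecided.

In an earlier version of \cite{GL}, Giannitsi and Lacey asked whether the two-parameter square function satisfies $\int_V(S1_V)^2\geq c|V|$, and they suggested considering Muckenhoupt weights. The current version treats $d=2$, as well as $d=1$ with $A_2$ weights. Theorem \ref{theo_main} gives a stronger conclusion for all $d$ and all $A_\infty$ weights.

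\begin{cor}\label{cor_indicator}
Let $w\in A_\infty$ and let $|V|$ and $w(V)$ be finite. Then for all $\eps>0$
\[w\{x\in V\mid S1_V(x)\leq\eps\}\leq Ce^{-c\eps^{-2/d}}w(V),\]
and in particular $\int_V(S1_V)^2w\geq c\,w(V)$.
\end{cor}

Here and below, $c$ and $C$ are positive constants that depend only on $d$, $K$ and $\sigma$. Section \ref{sec_remarks} contains the proof of the corollary, the optimality of the exponents and further credits.

\section{Proof of the Case of Large \texorpdfstring{$\beta$}{beta}}

Let $A$ be the set on the left-hand side of a good-$\lambda$ inequality. We show that on most of $A$ only rectangles in which $A$ is not too sparse matter. We also show that the corresponding Haar functions, restricted to $A$, are almost orthogonal up to a logarithm. The second statement is the following proposition.

\begin{pro}\label{pro_restricted}
Let $E\subset\R^d$ be measurable, $0<\delta\leq1$ and $L=\log(e/\delta)$. For $f=\sum_Ra_Rh_R\in L^2(\R^d)$ let $g$ be the sum of those $a_Rh_R$ with $|E\cap R|\geq\delta|R|$. Then
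\begin{align}
\int_E(g^*)^2w&\leq CL^d\int_E(Sg)^2w,\label{eq_upper}\\
\int_E(Sg)^2w&\leq CL^d\int_E(f^*)^2w.\label{eq_lower}
\end{align}
\end{pro}

For the first statement fix $n\in\mathbb N$. A \textbf{cell} is a dyadic cube of side length $2^{-n}$, and a \textbf{simple set} is a finite union of cells. A \textbf{$k$-segment} is a rectangle whose $k$-th side has length at least $2^{-n}$ and whose other sides have length $2^{-n}$. Two $k$-segments are nested or disjoint. For a simple set $\Omega$ and $x\in\Omega$, let $I_k(x)$ be the $k$-th side of the largest $k$-segment that contains $x$ and lies in $\Omega$. Let $\hat I_k(x)$ be its dyadic parent, and put
\[\hat B(x)=\hat I_1(x)\times\dots\times\hat I_d(x).\]

\begin{pro}\label{pro_geometry}
Let $A\subset\Omega$ be simple sets and $0<\theta\leq\frac12$. There is $A'\subset A$ with $w(A\setminus A')\leq\theta w(\Omega)$ and the following property. If $x\in A'$ and $R$ is a rectangle with sides of length at least $2^{-n}$ and $x\in R\subset\hat B(x)$, then $|A\cap R|\geq\theta^C|R|$.
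\end{pro}

Theorem \ref{theo_main} follows quickly from these two propositions. The first rests on Lemmas \ref{lem_above}, \ref{lem_below} and \ref{lem_power}, and the second on Lemma \ref{lem_box}.

We use two elementary facts. With $\rho=\sigma/(1+\sigma)$, H\"older's inequality gives for measurable $F\subset R$
\begin{equation}\label{eq_ainfty}
\frac{w(F)}{w(R)}\leq K\Bigl(\frac{|F|}{|R|}\Bigr)^\rho,\qquad\frac{|F|}{|R|}\leq K\Bigl(\frac{w(F)}{w(R)}\Bigr)^\rho.
\end{equation}
Next, let $x\in I_1\times\dots\times I_d$ and $I_k\subset J_k\in\D$. For $\Gamma\subset\{1,\dots,d\}$ let $R_\Gamma$ have the side $J_k$ for $k\in\Gamma$ and the side $I_k$ otherwise. Then
\begin{equation}\label{eq_alternating}
\sum_\Gamma(-1)^{|\Gamma|}\av f_{R_\Gamma}=\sum_{Q:\ I_k\subsetneq Q_k\subset J_k\text{ for all }k}a_Qh_Q(x),
\end{equation}
where $Q_k$ denotes the $k$-th side of $Q$. Indeed, $\av{h_{Q_k}}_{I_k}-\av{h_{Q_k}}_{J_k}$ equals $h_{Q_k}(x_k)$ if $I_k\subsetneq Q_k\subset J_k$, and it vanishes otherwise.

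We begin in one variable. Let $\D_n$ be the set of dyadic intervals in $[-2^n,2^n)$ of length greater than $2^{-n}$. In the next two lemmas, $v$ and $v^p$ are nonnegative and locally integrable, $\phi=\sum_Ja_Jh_J$, and sums over $J$ run through $\D_n$. Put
\[t_J(v)=\frac{\int vh_J}{\int_Jv}\in[-1,1],\]
with $0/0=0$. The means of $v$ on the two halves of $J$ are $(1\mp t_J(v))\av v_J$.

\begin{lem}\label{lem_above}
Let $1<p\leq2$ and $t_J=t_J(v)$. Then
\begin{equation}\label{eq_above1}
\sum_Ja_J^2|J|\av v_J^p\leq2\int\phi^2v^p+16\sum_J\av\phi_J^2\,t_J^2|J|\av v_J^p.
\end{equation}
If $F$ is measurable and $0\leq F_J\leq\inf_JF$ for all $J$, then
\begin{equation}\label{eq_above2}
\sum_JF_J^2\,t_J^2|J|\av v_J^p\leq\frac2{p-1}\int F^2v^p.
\end{equation}
\end{lem}

\begin{proof}
For $|t|\leq1$ put
\[m(t)=\frac{(1+t)^p+(1-t)^p}2,\qquad\ell(t)=\frac{(1+t)^p-(1-t)^p}2.\]
Convexity of $s^{p-2}$ gives $m''\geq p(p-1)$, and concavity of $s^{p-1}$ gives $0\leq\ell'\leq p$. Hence $m(t)\geq1+\frac{p-1}2t^2$ and $|\ell(t)|\leq2|t|$.

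Define the energy $\mathcal E_J=\av\phi_J^2|J|\av v_J^p$. With $a=a_J$, $b=\av\phi_J$ and $t=t_J$ we have
\begin{align*}
\mathcal E_{\lh J}+\mathcal E_{\rh J}-\mathcal E_J&=\bigl[(a^2+b^2)m(t)+2ab\,\ell(t)-b^2\bigr]|J|\av v_J^p\\
&\geq\bigl[\tfrac12a^2-8b^2t^2\bigr]|J|\av v_J^p.
\end{align*}
Summing over $\D_n$, the left-hand side telescopes. The function $\phi$ is constant on dyadic intervals of length $2^{-n}$, so by Jensen's inequality their total energy is at most $\int\phi^2v^p$. This proves \eqref{eq_above1}.

Telescoping $|J|\av v_J^p$ in the same way gives
\[\sum_Jt_J^2|J|\av v_J^p\leq\frac2{p-1}\int v^p.\]
Apply this to $v1_{\{F^2>s\}}$, which agrees with $v$ on every $J$ with $F_J^2>s$. Keep only those $J$ and integrate over $s>0$ to obtain \eqref{eq_above2}.
\end{proof}

\begin{lem}\label{lem_below}
Let $\frac12\leq p<1$ and $v>0$. Then
\begin{equation}\label{eq_below1}
\int\phi^2v^p\leq\frac{19}{1-p}\sum_Ja_J^2|J|\av v_J^p.
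\end{equation}
If $\Phi$ is a countable family of such sums $\phi$, all of which satisfy $|a_J|\leq c_J$, then
\begin{equation}\label{eq_below2}
\int\sup_{\phi\in\Phi}(\phi^*)^2\,v^p\leq8\int\sup_{\phi\in\Phi}\phi^2\,v^p+\frac{72}{1-p}\sum_Jc_J^2|J|\av v_J^p.
\end{equation}
\end{lem}

\begin{proof}
Put $s_J=t_J(v^p)$ and $D=\sum_J|s_J|c_J1_J$. We first show that
\begin{equation}\label{eq_drift}
\int D^2v^p\leq\frac9{1-p}\sum_Jc_J^2|J|\av v_J^p.
\end{equation}
Let $G_J=\av{v^p}_J^{1/2}\av v_J^{p/2}$. By Jensen's inequality $\av{v^p}_J\leq G_J\leq\av v_J^p$. Write $s=s_J$, $t=t_J(v)$ and $r=1/(2-p)$. We have $r(1-r)\geq\frac49(1-p)$, and therefore
\[\frac{(1+s)^r+(1-s)^r}2\leq1-\frac{r(1-r)}2s^2\leq1-2\gamma,\qquad\text{where }\gamma=\frac{(1-p)s^2}9.\]
H\"older's inequality with the exponents $2r$ and $2/p$ now gives
\[\frac{G_{\lh J}+G_{\rh J}}{2G_J}=\frac12\sum_\pm(1\pm s)^{1/2}(1\pm t)^{p/2}\leq(1-2\gamma)^{1-p/2}\leq1-\gamma.\]
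Let $b_J=\sum_{J'\supsetneq J}|s_{J'}|c_{J'}$ and $\mathcal E_J=b_J^2|J|G_J$. On both halves of $J$ the number $b_J$ is replaced by $b_J+|s|c_J$. Since
\[(1-\gamma)(b_J+|s|c_J)^2\leq b_J^2+\frac9{1-p}c_J^2,\]
we obtain
\[\mathcal E_{\lh J}+\mathcal E_{\rh J}-\mathcal E_J\leq\frac9{1-p}c_J^2|J|\av v_J^p.\]
The two intervals of length $2^n$ have energy $0$, and those of length $2^{-n}$ have total energy at least $\int D^2v^p$. Summation gives \eqref{eq_drift}.

The functions $h_J-s_J1_J$ have mean zero for the measure $v^p\,dx$ and are orthogonal in $L^2(v^p)$. Their squared norms are at most $\int_Jv^p\leq|J|\av v_J^p$. Write
\[\phi=\sum_Ja_J(h_J-s_J1_J)+\sum_Ja_Js_J1_J\]
and use \eqref{eq_drift} with $c_J=|a_J|$. This gives \eqref{eq_below1}, because $2+\frac{18}{1-p}\leq\frac{19}{1-p}$.

On any $I\in\D$ we have $\phi=\av\phi_I+\sum_{J\subset I}a_Jh_J$. Integrating against $v^p$ yields
\[\av\phi_I\int_Iv^p=\int_I\Bigl(\phi-\sum_{J\subset I}a_Js_J1_J\Bigr)v^p.\]
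Hence $\sup_\Phi\phi^*$ is bounded by the dyadic maximal function of $\sup_\Phi|\phi|+D$, taken with respect to $v^p\,dx$. By Doob's inequality this operator has norm at most $2$ on $L^2(v^p)$. Together with \eqref{eq_drift} this gives \eqref{eq_below2}.
\end{proof}

The next lemma carries both estimates over to $d$ variables.

\begin{lem}\label{lem_power}
Let $f=\sum_Ra_Rh_R$ be a finite sum, and let $v$ and $v^p$ be nonnegative and locally integrable on $\R^d$. Then
\begin{align}
\sum_Ra_R^2|R|\av v_R^p&\leq\Bigl(\frac{34}{p-1}\Bigr)^d\int(f^*)^2v^p,&&1<p\leq2,\label{eq_power1}\\
\int(f^*)^2v^p&\leq\Bigl(\frac{224}{1-p}\Bigr)^d\sum_Ra_R^2|R|\av v_R^p,&&\tfrac12\leq p<1.\label{eq_power2}
\end{align}
\end{lem}

\begin{proof}
We use induction on $d$. For $d=0$ the functions are numbers and there is nothing to prove. Let $C_{d-1}$ be the constant for $d-1$ variables. Choose $n$ such that the sides of all rectangles in the sum belong to $\D_n$. Write points as $(x,y)\in\R^{d-1}\times\R$ and rectangles as $Q\times J$. Expand
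\[f(x,y)=\sum_Q\phi_Q(y)h_Q(x)=\sum_J\psi_J(x)h_J(y),\]
and put $v_Q(y)=\av{v(\cdot,y)}_Q$ and $v_J(x)=\av{v(x,\cdot)}_J$.

Let $p>1$. We apply \eqref{eq_above1} to $\phi_Q$ and $v_Q$, multiply by $|Q|$ and sum over $Q$. This bounds the left-hand side of \eqref{eq_power1} by
\begin{equation}\label{eq_twoterms}
2\int\sum_Q\phi_Q(y)^2|Q|v_Q(y)^p\,dy+16\sum_J|J|\sum_Q\av{\phi_Q}_J^2|Q|\,t_J(v_Q)^2\av v_{Q\times J}^p.
\end{equation}
The maximal function of $f(\cdot,y)$ is at most $f^*(\cdot,y)$. By the induction hypothesis the first term is therefore at most $2C_{d-1}\int(f^*)^2v^p$.

For the second term put $t_J(x)=t_J(v(x,\cdot))$ and $u_J=|t_J|^{2/p}v_J$. The number $t_J(v_Q)$ is the mean of $t_J(x)$ over $Q$ with respect to $v_J(x)\,dx$. Since $2/p\geq1$, Jensen's inequality gives
\[t_J(v_Q)^2\av v_{Q\times J}^p\leq\av{u_J}_Q^p.\]
The numbers $\av{\phi_Q}_J$ are the Haar coefficients of $f_J(x)=\av{f(x,\cdot)}_J$. The induction hypothesis for $f_J$ and $u_J$ thus bounds the second term in \eqref{eq_twoterms} by
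\[16C_{d-1}\int\sum_Jf_J^*(x)^2\,t_J(x)^2|J|v_J(x)^p\,dx.\]
We have $f_J^*(x)\leq f^*(x,y)$ for all $y\in J$. By \eqref{eq_above2} the last expression is at most $\frac{32}{p-1}C_{d-1}\int(f^*)^2v^p$. This proves \eqref{eq_power1}.

Let $p<1$. After adding a small constant to $v$ we may assume $v>0$. For fixed $x$ apply \eqref{eq_below2} to the functions $y\mapsto\av{f(\cdot,y)}_Q$ with $Q\ni x$. Their Haar coefficients are $\av{\psi_J}_Q$, so we may take $c_J=\psi_J^*(x)$. Integration in $x$ gives
\[\int(f^*)^2v^p\leq8\iint\bigl(f(\cdot,y)^*(x)\bigr)^2v(x,y)^p\,dx\,dy+\frac{72}{1-p}\sum_J|J|\int(\psi_J^*)^2v_J^p.\]
By the induction hypothesis this is at most
\[8C_{d-1}\sum_Q|Q|\int\phi_Q^2v_Q^p+\frac{72}{1-p}C_{d-1}\sum_Ra_R^2|R|\av v_R^p.\]
We apply \eqref{eq_below1} to the first term. Since $8\cdot19+72=224$, this proves \eqref{eq_power2}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro_restricted}]
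Let $p=1\pm\frac\sigma{2L}$ and $v=w^{1/p}1_E$, so that $v^p=w1_E$ and $|1/p-1|\leq\sigma/L\leq\sigma$. We claim that
\begin{equation}\label{eq_compare}
c\,w(E\cap R)\leq|R|\av v_R^p\leq Cw(E\cap R)\qquad\text{if }|E\cap R|\geq\delta|R|.
\end{equation}
By homogeneity we may assume $\av w_R=1$. The function $\Lambda(s)=\log\av{w^s1_E}_R$ is convex on $[0,1+\sigma]$, with $\Lambda(0)\leq0$ and $\Lambda(1+\sigma)\leq\log K$. By \eqref{eq_ainfty} we have $-CL\leq\Lambda(1)\leq0$. For $0\leq h\leq\sigma$, convexity shows that both numbers $\Lambda(1\pm h)-\Lambda(1)$ are at most $CLh$ and that their sum is nonnegative. Hence both have absolute value at most $CLh$. It follows that $|p\Lambda(1/p)-\Lambda(1)|\leq C$, which is \eqref{eq_compare}.

Note that $\int_E(Sg)^2w$ is the sum of $a_R^2w(E\cap R)$ over the rectangles in \eqref{eq_compare}. So for finite sums, \eqref{eq_upper} follows from \eqref{eq_power2} applied to $g$, and \eqref{eq_lower} follows from \eqref{eq_power1} applied to $f$.

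In general, let $f_n$ and $g_n$ be the parts of the two series in which all sides belong to $\D_n$. Then $g^*\leq\liminf g_n^*$, so \eqref{eq_upper} follows from Fatou's lemma. By \eqref{eq_alternating} we have $f_n^*\leq2^df^*$, so \eqref{eq_lower} follows by monotone convergence.
\end{proof}

We turn to the geometry. For a simple set $\Omega$ and $0<\eta\leq1$ let $\Omega^{k,\eta}$ be the union of all $k$-segments $\Sigma$ with $|\Omega\cap\Sigma|\geq\eta|\Sigma|$. It is a simple set containing $\Omega$. Applying \eqref{eq_ainfty} to the maximal such segments gives
\begin{equation}\label{eq_enlarge}
w(\Omega^{k,\eta})\leq(K/\eta)^{1/\rho}w(\Omega).
\end{equation}
For $x\in\Omega$ and $1\leq m\leq d$ let $B_m(x)$ be the rectangle containing $x$ whose first $m$ sides are $I_1(x),\dots,I_m(x)$ and whose other sides have length $2^{-n}$.

\begin{lem}\label{lem_box}
Let $\Omega$ be a simple set, $1\leq m\leq d$ and $0<\theta\leq\frac12$. There are simple sets $Z$ and $U$ with
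\[w(Z)\leq\theta w(\Omega),\qquad w(U)\leq\theta^{-C}w(\Omega),\]
such that $B_m(x)\subset U$ for all $x\in\Omega\setminus Z$.
\end{lem}

\begin{proof}
For $m=1$ take $Z=\emptyset$ and $U=\Omega$. Let $m\geq2$, and assume the lemma for $m-1$ and all simple sets. The parameters $\eta,\theta'\in(0,\frac12]$ will be fixed at the end.

The set $\Omega$ is the disjoint union of its maximal $m$-segments $\Sigma$. Fix such a $\Sigma$ and $k<m$. The intervals $I_k(x)$ with $x\in\Sigma$ are nested, because they all contain the $k$-th side of $\Sigma$. Let $I_k^\Sigma$ be the largest among them for which
\begin{equation}\label{eq_quantile}
|\{x\in\Sigma\mid I_k(x)\supset I_k^\Sigma\}|\geq\eta|\Sigma|.
\end{equation}
By maximality, the set $\{x\in\Sigma\mid I_k(x)\supsetneq I_k^\Sigma\}$ has measure less than $\eta|\Sigma|$. Let $Z_1$ be the union of these sets over all $\Sigma$ and $k<m$. By \eqref{eq_ainfty},
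\[w(Z_1)\leq dK\eta^\rho w(\Omega).\]

Put $\Omega'=\Omega^{m,\eta}$, and mark the objects that belong to $\Omega'$ with a prime. Replace the $k$-th side of $\Sigma$ by any dyadic subinterval of $I_k^\Sigma$ of length $2^{-n}$. By \eqref{eq_quantile}, at least the fraction $\eta$ of the resulting $m$-segment lies in $\Omega$, so all of it lies in $\Omega'$. Consequently
\begin{equation}\label{eq_everypoint}
I_k^\Sigma\subset I_k'(x)\qquad\text{for every }x\in\Sigma\text{ and }k<m.
\end{equation}
Apply the induction hypothesis to $\Omega'$ with the parameter $\theta'$, and call the resulting sets $Z'$ and $U'$. Define
\[Z=Z_1\cup(Z')^{m,1/2},\qquad U=(U')^{m,1/2}.\]

Let $x\in\Sigma\setminus Z$. Then less than half of $\Sigma$ lies in $Z'$. For each $y\in\Sigma\setminus Z'$ we have $B_{m-1}'(y)\subset U'$. Let $B^\Sigma$ be the rectangle obtained from $\Sigma$ by replacing its first $m-1$ sides by $I_1^\Sigma,\dots,I_{m-1}^\Sigma$. Cut it into slabs of thickness $2^{-n}$ in direction $m$. By \eqref{eq_everypoint} at least half of these slabs lie in $U'$, and hence $B^\Sigma\subset U$. Since $x\notin Z_1$, we conclude that $B_m(x)\subset B^\Sigma\subset U$.

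Finally, \eqref{eq_enlarge} gives
\[w(Z)\leq C\bigl(\eta^\rho+\theta'\eta^{-1/\rho}\bigr)w(\Omega),\qquad w(U)\leq C(\theta')^{-C}\eta^{-1/\rho}w(\Omega).\]
It remains to choose first $\eta$ and then $\theta'$ as sufficiently large powers of $\theta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro_geometry}]
Take $Z$ and $U$ from Lemma \ref{lem_box} with $m=d$ and $\theta/2$. Replace $U$ by $U^{k,1/2}$ successively for $k=1,\dots,d$. Then $\hat B(x)\subset U$ for all $x\in\Omega\setminus Z$, and we still have $w(U)\leq\theta^{-C}w(\Omega)$.

Put $A_0=A$. For $k=1,\dots,d$ obtain $A_k$ from $A_{k-1}$ by removing all $k$-segments $\Sigma\subset U$ with $|A_{k-1}\cap\Sigma|<\eta|\Sigma|$. Applying \eqref{eq_ainfty} to the maximal such segments gives
\[w(A_{k-1}\setminus A_k)\leq K\eta^\rho w(U).\]
If $\eta$ is a sufficiently large power of $\theta$, then $A'=A_d\setminus Z$ satisfies $w(A\setminus A')\leq\theta w(\Omega)$.

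Let $R\subset U$ be a rectangle that is a union of cells, whose last $d-k$ sides have length $2^{-n}$, and which meets $A_k$. We claim that $|A\cap R|\geq\eta^k|R|$. This is clear for $k=0$. For $k\geq1$, cut $R$ into slabs of thickness $2^{-n}$ in direction $k$. Consider the $k$-segment that crosses $R$ and passes through a point of $A_k$. It was not removed, so at least the fraction $\eta$ of the slabs meet $A_{k-1}$. The claim follows by induction, and its case $k=d$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo_main} in the case of large $\beta$]
We may assume $\lambda=1$. If $f$ is replaced by its conditional expectation on the cells of side length $2^{-n}$, the resulting functions $f^*$, $Sf$ and $(Tf)^*$ increase to the original ones as $n\to\infty$. By Fatou's lemma we may therefore assume that $f$ is constant on cells. Then $a_R=0$ unless all sides of $R$ are longer than $2^{-n}$, and the three functions are constant on cells and belong to $L^2$.

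In the inequality under consideration, let $A$ be the set on the left, $\Omega$ the set on the right, and $\theta$ the exponential factor. Then $A\subset\Omega$ are simple sets, and we must show $w(A)\leq2\theta w(\Omega)$. This is trivial for $\theta>\frac12$, so let $\theta\leq\frac12$. Take $A'$ from Proposition \ref{pro_geometry}. Take $g$ from Proposition \ref{pro_restricted} with $E=A$ and $\delta=\theta^C$, so that $L\leq C\log(1/\theta)$. For $x\in A'$, the functions $f$ and $g$ have the same coefficients on all rectangles $Q$ with $x\in Q\subset\hat B(x)$. It suffices to prove
\begin{equation}\label{eq_half}
w(A')\leq\tfrac12w(A),
\end{equation}
because then $w(A)\leq2w(A\setminus A')\leq2\theta w(\Omega)$.

Consider \eqref{eq_one}. Let $x\in A'$, and let $R=I_1\times\dots\times I_d$ contain the cell of $x$. We use \eqref{eq_alternating} with $J_k=I_k\cup\hat I_k(x)$. For $\Gamma\neq\emptyset$ the rectangle $R_\Gamma$ contains a segment that does not lie in $\Omega$, and hence $|\av f_{R_\Gamma}|\leq1$. Every $Q$ on the right-hand side of \eqref{eq_alternating} satisfies $x\in Q\subset\hat B(x)$. That side is therefore the same for $f$ and $g$, and by \eqref{eq_alternating} for $g$ its absolute value is at most $2^dg^*(x)$. It follows that
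\begin{equation}\label{eq_pointwise}
f^*\leq2^d-1+2^dg^*\qquad\text{on }A'.
\end{equation}
Since $f^*>\beta$ and $Sg\leq Sf\leq\eps$ on $A$, inequality \eqref{eq_upper} yields
\[(\beta-2^d+1)^2w(A')\leq4^d\int_A(g^*)^2w\leq C\log(1/\theta)^d\eps^2w(A).\]
This implies \eqref{eq_half} if the constant $c$ in the definition of $\theta$ is small enough.

For \eqref{eq_two} the same argument gives \eqref{eq_pointwise} for $Tf$ and $Tg$. We apply \eqref{eq_upper} to $Tf$, use $S(Tg)\leq Sg$, and then apply \eqref{eq_lower}. The result is
\[(\beta-2^d+1)^2w(A')\leq CL^{2d}\int_A(f^*)^2w\leq C\log(1/\theta)^{2d}\eps^2w(A),\]
and \eqref{eq_half} follows again.

For \eqref{eq_three} let $x\in A'$ and fix $k$. The rectangles $Q\ni x$ with $a_Q\neq0$ and $Q_k\supset\hat I_k(x)$ all contain the $k$-segment through $x$ with side $\hat I_k(x)$. So they have a common point outside $\Omega$, and together they contribute at most $1$ to $Sf(x)^2$. A rectangle $Q\ni x$ with $a_Q\neq0$ that is of this kind for no $k$ lies in $\hat B(x)$. Hence $(Sf)^2\leq d+(Sg)^2$ on $A'$, and \eqref{eq_lower} gives
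\[(\beta^2-d)w(A')\leq\int_A(Sg)^2w\leq C\log(1/\theta)^d\eps^2w(A).\]
For small $c$ this is \eqref{eq_half}.
\end{proof}

\section{Proof of the Case of Small \texorpdfstring{$\beta$}{beta}}\label{sec_small}

Let $w=1$. The counterexamples are built from the intervals $P_j=[1-2^{-j},1)$, which satisfy $P_{j+1}=\rh{P_j}$, and from the functions
\[\xi_n=\sum_{j=0}^{n-1}h_{P_j},\qquad\zeta_n=\sum_{j=0}^{n-1}(-1)^jh_{P_j},\qquad\varphi_{n,m}=\frac1{2^m-1}\sum_{j=0}^{m-1}2^jh_{P_{n+j}}.\]

\begin{lem}\label{lem_blocks}
For $n,m\geq1$ the following holds.
\begin{enumerate}
\item We have $\xi_n^*\leq n$ and $\zeta_n^*\leq2$, and $\xi_n=n$ on $P_n$.
\item We have $S\xi_n=S\zeta_n\leq\sqrt n$, with equality on $P_n$.
\item The function $\varphi_{n,m}$ equals $1$ on $P_{n+m}$, equals $-1/(2^m-1)$ on $P_n\setminus P_{n+m}$, and vanishes elsewhere. Moreover $S\varphi_{n,m}\leq1$.
\end{enumerate}
\end{lem}

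\begin{proof}
On $\lh{P_j}$ with $j<n$ we have $\xi_n=j-1$ and $\zeta_n\in\{-1,2\}$. On $P_n$ we have $\xi_n=n$ and $\zeta_n\in\{0,1\}$. The values of $\varphi_{n,m}$ follow from $1+2+\dots+2^{j-1}=2^j-1$. The bounds for the square functions can be read off the coefficients.
\end{proof}

The next proposition contains the negative part of Theorem \ref{theo_main}.

\begin{pro}\label{pro_counter}
Let $\beta<2^d-1$. There is $\alpha>0$ such that for every $\eps>0$ there are $f$, $\tilde f$, $\lambda$ and a Haar multiplier $T$ with
\[f=T\tilde f,\qquad Sf\leq\eps\lambda,\qquad\tilde f^*\leq\eps\lambda,\qquad|\{f^*>\beta\lambda\}|>\alpha|\{f^*>\lambda\}|.\]
Furthermore, for every $\eps>0$ there is $f$ with $f^*\leq\eps$ for which the sets $\{Sf>\sqrt d\}$ and $\{Sf>1\}$ coincide and have positive measure.
\end{pro}

\begin{proof}
Choose $m$ so large that $\lambda=(1+\frac2{2^m-1})^d$ satisfies $\beta\lambda<2^d-1$. With $\varphi=\varphi_{n,m}$ put
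\[f=(2\varphi)^{\otimes d}-\Bigl(2\varphi-\frac{\xi_n}n\Bigr)^{\otimes d},\qquad\tilde f=(2\varphi)^{\otimes d}-\Bigl(2\varphi-\frac{\zeta_n}n\Bigr)^{\otimes d}.\]
Then $f=T\tilde f$, where $T$ changes the sign of $h_{P_j}$ for odd $j<n$ in each variable. When the tensor powers are expanded, the term $(2\varphi)^{\otimes d}$ cancels. Lemma \ref{lem_blocks} therefore gives
\[Sf\leq(2+n^{-1/2})^d-2^d,\qquad\tilde f^*\leq(2+2/n)^d-2^d.\]
Both bounds tend to $0$ as $n\to\infty$.

If $J\subset P_n$, then $\xi_n/n=1$ on $J$. For all other $J\in\D$ we have $\av\varphi_J=0$. In both cases
\[|\av{2\varphi-\xi_n/n}_J|\leq1+\frac2{2^m-1}.\]
If a rectangle $R$ does not lie in $P_n^d$, then $\av{\varphi^{\otimes d}}_R=0$ and hence $|\av f_R|\leq\lambda$. Thus $\{f^*>\lambda\}\subset P_n^d$. On the other hand, $f=2^d-1>\beta\lambda$ on $P_{n+m}^d$. The first claim follows with $\alpha=2^{-md-1}$.

For the second claim take
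\[f(x)=\frac1{\sqrt n}\Bigl(\sum_{k=1}^d\zeta_n(x_k)\prod_{l\neq k}h_{P_n}(x_l)+\prod_{l=1}^dh_{P_n}(x_l)\Bigr).\]
Then $f^*\leq(2d+1)/\sqrt n$. The $d+1$ summands involve disjoint families of rectangles, so $(Sf)^2=d+\frac1n$ on $P_n^d$. If $x_k\notin P_n$, only the $k$-th summand can contribute to $Sf(x)$, and hence $Sf(x)\leq1$.
\end{proof}

\section{Remarks}\label{sec_remarks}

\subsection{Optimality of the Exponents}

Fix $\beta$ and let $w=1$. The function $f=\xi_n^{\otimes d}$ equals $n^d$ on $P_n^d$ and satisfies $Sf\leq n^{d/2}$, and $f^*$ is supported in the unit cube. Take $\lambda=n^d/(2\beta)$ and $\eps=2\beta n^{-d/2}$. The ratio of the two measures in \eqref{eq_one} is then at least
\[2^{-nd}=\exp\bigl(-d\log2\,(2\beta/\eps)^{2/d}\bigr).\]
The function $f=\zeta_n^{\otimes d}$ satisfies $f^*\leq2^d$ and $Sf=n^{d/2}$ on $P_n^d$, and $Tf=\xi_n^{\otimes d}$ for the multiplier from Section \ref{sec_small}. It gives a ratio of at least $2^{-nd}$ in \eqref{eq_three} with $\eps=2^{d+1}\beta n^{-d/2}$, and in \eqref{eq_two} with $\eps=2^{d+1}\beta n^{-d}$. So none of the three powers of $\eps$ can be improved.

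\subsection{Further Remarks on Theorem \ref{theo_main}}

To prove Corollary \ref{cor_indicator}, note that $1_V^*=1$ almost everywhere on $V$. Inequality \eqref{eq_one} with $\beta=2^d$ and $\lambda=2^{-d-1}$ gives
\[w\{x\in V\mid S1_V(x)\leq\eps\}\leq2e^{-c\eps^{-2/d}}w\{1_V^*>2^{-d-1}\}.\]
The weight belongs to $A_r$ with $r=1+1/\sigma$. Muckenhoupt's theorem, applied in each variable, shows that $f\mapsto f^*$ is bounded on $L^r(w)$. Hence the last measure is at most $Cw(V)$. Fixing a small $\eps$ gives the second claim of the corollary.

The theorem also shows that $f^*$ and $Sf$ are comparable at most points. For $0<r<\infty$ we have
\[\int_{\{Sf\leq\eps f^*\}}(f^*)^rw\leq C_re^{-c\eps^{-2/d}}\int(f^*)^rw,\]
and the same holds with $f^*$ and $Sf$ interchanged. To see this, split the domain according to $2^j<f^*\leq2^{j+1}$. Apply \eqref{eq_one} with $\beta=2^d$, $\lambda=2^{j-d}$ and $2^{d+1}\eps$ in place of $\eps$, multiply by $2^{(j+1)r}$ and sum over $j\in\mathbb Z$. For the interchanged version use \eqref{eq_three}. These are multiparameter forms of ratio inequalities such as those in \cite{FGSS}.

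\subsection{Related Topics}

Consider \eqref{eq_lower} for $d=1$, $w=1$, $E\subset[0,1)$ and $f=g$, with $f^*$ replaced by $|f|$. Weigt \cite{Wei} proved that this stronger inequality holds with some constant exactly when $\delta>\frac23$. Proposition \ref{pro_restricted} shows that the maximal function removes the threshold, at a logarithmic cost.

Several other steps have predecessors. The use of the squared density of a set as a cutoff is Merryfield's idea \cite{Mer}, and Rey \cite{Rey} transferred it to martingales. It corresponds to $p=2$ in \eqref{eq_power1}. For our application the exponent must be allowed to approach $1$, with the right growth of the constant. Weighted bounds of the type \eqref{eq_power2} go back to \cite{CWW}, and for two parameters and $f$ in place of $f^*$ to Wilson \cite{Wil}. Martikainen \cite[Section 4]{Mar} iterates square function estimates that are related to \eqref{eq_above2}. The removal of sparse segments in the proof of Proposition \ref{pro_geometry} is a form of the Solyanik estimates of Hagelstein and Parissis \cite{HP}. Lemma \ref{lem_box} resembles Journ\'e's lemma \cite{Jou} in that it enlarges a set in one direction at a time, but we have not found it in the literature.

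We close with two questions that the proof does not answer.

\begin{que}
Let $d\geq2$ and $\beta=2^d-1$. Does \eqref{eq_one} hold with some factor that tends to $0$ as $\eps\to0$?
\end{que}

\begin{que}
Does Theorem \ref{theo_main} have an analogue for the area integral and the nontangential maximal function of separately harmonic functions on the polydisc?
\end{que}

\begin{thebibliography}{99}

\bibitem{Bro} J. Brossard, R\'egularit\'e des martingales \`a deux indices et in\'egalit\'es de normes, in: \emph{Processus al\'eatoires \`a deux indices}, Lecture Notes in Math. 863, Springer, 1981.

\bibitem{Bur} D. L. Burkholder, Distribution function inequalities for martingales, \emph{Ann. Probab.} 1 (1973), 19--42.

\bibitem{BG} D. L. Burkholder and R. F. Gundy, Extrapolation and interpolation of quasi-linear operators on martingales, \emph{Acta Math.} 124 (1970), 249--304.

\bibitem{CWW} S.-Y. A. Chang, J. M. Wilson and T. H. Wolff, Some weighted norm inequalities concerning the Schr\"odinger operators, \emph{Comment. Math. Helv.} 60 (1985), 217--246.

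\bibitem{Che} J. Chen, Fefferman--Stein type distribution function inequalities on product spaces, arXiv:2611.11186.

\bibitem{CF} R. R. Coifman and C. Fefferman, Weighted norm inequalities for maximal functions and singular integrals, \emph{Studia Math.} 51 (1974), 241--250.

\bibitem{FGSS} R. Fefferman, R. Gundy, M. Silverstein and E. M. Stein, Inequalities for ratios of functionals of harmonic functions, \emph{Proc. Nat. Acad. Sci. USA} 79 (1982).

\bibitem{GL} C. Giannitsi and M. T. Lacey, Localized lower bounds for square functions of indicator functions, arXiv:2307.05692. Earlier version: Lower estimate on square function of an indicator set.

\bibitem{GS} R. F. Gundy and E. M. Stein, $H^p$ theory for the poly-disc, \emph{Proc. Nat. Acad. Sci. USA} 76 (1979), 1026--1029.

\bibitem{HP} P. Hagelstein and I. Parissis, Weighted Solyanik estimates for the strong maximal function, \emph{Publ. Mat.} 62 (2018), 133--159.

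\bibitem{Jou} J.-L. Journ\'e, A covering lemma for product spaces, \emph{Proc. Amer. Math. Soc.} 96 (1986), 593--598.

\bibitem{LPW} J. Li, J. Pipher and L. Wu, Chernoff--Hoeffding inequalities, almost orthogonality and bounded multi-parameter square functions, arXiv:2611.39239.

\bibitem{Mar} H. Martikainen, The Zygmund conjecture and the geometry of multiparameter maximal operators, arXiv:2609.23895.

\bibitem{Mer} K. G. Merryfield, On the area integral, Carleson measures and $H^p$ in the polydisc, \emph{Indiana Univ. Math. J.} 34 (1985), 663--685.

\bibitem{Pip} J. Pipher, Bounded double square functions, \emph{Ann. Inst. Fourier} 36 (1986), no. 2, 69--82.

\bibitem{Rey} G. Rey, Merryfield's inequality for multiparameter martingales, arXiv:2506.02974.

\bibitem{Wei} J. Weigt, Almost-orthogonality of restricted Haar-functions, arXiv:1807.10809.

\bibitem{Wil} J. M. Wilson, Some two-parameter square function inequalities, \emph{Indiana Univ. Math. J.} 40 (1991), 419--442.

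\end{thebibliography}

\end{document}
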